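\documentclass[11pt]{article}
\usepackage{amsmath,amsthm,amssymb}
\usepackage{hyperref}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}
\newtheorem{prop}{Proposition}
\newtheorem{lemma}{Lemma}
\newtheorem{defn}{Definition}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\p}{\mathbb{P}}
\newcommand{\CO}{\mathcal{O}}
\newcommand{\CX}{\mathcal{X}}
\newcommand{\CC}{\mathcal{C}}
\newcommand{\CQ}{\mathcal{Q}}
\newcommand{\m}{\mathfrak{m}}
\newcommand{\eps}{\varepsilon}
\newcommand{\Rb}{\overline{R}}
\DeclareMathOperator{\CH}{CH}
\DeclareMathOperator{\Br}{Br}
\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\Res}{Res}
\DeclareMathOperator{\res}{res}
\DeclareMathOperator{\dlog}{dlog}

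\begin{document}
\title{The local-global conjecture for zero-cycles\\ on some surfaces of general type}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Conjecture (E) of Colliot-Th\'el\`ene, Sansuc, Kato and Saito predicts that the Brauer group accounts for all relations between the local zero-cycles of a variety over a number field.

We prove the conjecture, unconditionally and at all primes, for infinitely many simply connected surfaces of general type over $\Q$, of arbitrarily large geometric genus. The construction also yields K3 surfaces and properly elliptic surfaces.

The main step is local. We show that the group of zero-cycles of degree $0$ of a surface over $\Q_p$ is divisible whenever the surface has a suitable regular model. The special fiber may have a node if $p$ is odd. For $p=2$ a condition on the Cartier operator appears.

As an application, we give an explicit criterion for Conjecture (E) for surfaces in $\p^3$ with squarefree discriminant.
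\end{abstract}

\setcounter{tocdepth}{1}
\tableofcontents
\addtocounter{section}{-1}

\section{Introduction}
\subsection{The local-global conjecture}
Let $X$ be a smooth projective geometrically connected variety over $\Q$. Consider the adelic Chow group
\[
\CH_{0,\mathbb{A}}(X)=\prod_p \CH_0(X_{\Q_p})\ \times\ \CH_0(X_\R)/N_{\C/\R}\CH_0(X_\C),
\]
and write $\widehat{M}=\varprojlim M/nM$ for an abelian group $M$. Brauer classes can be evaluated on local zero-cycles. The exact sequence of class field theory
\begin{equation}\label{cft}
0\to \Br(\Q)\to \bigoplus_v \Br(\Q_v)\to \Q/\Z\to 0
\end{equation}
therefore gives a complex
\begin{equation}\label{E}
\widehat{\CH_0(X)}\to \widehat{\CH_{0,\mathbb{A}}(X)}\to \Hom(\Br(X),\Q/\Z).
\end{equation}
The following conjecture goes back to Colliot-Th\'el\`ene and Sansuc \cite{CTS81} and to Kato and Saito \cite{KS86}, see also \cite{CT95,Wit12}.

\vspace{8pt}
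\noindent{\bf Conjecture (E).} {\em The complex \eqref{E} is exact.}
\vspace{8pt}

The conjecture holds for curves whose Jacobian has finite Tate--Shafarevich group \cite{Sai89}. Beginning with Salberger's theorem on conic bundles \cite{Sal88}, it has been proved for many rationally connected varieties and for fibrations into such varieties, see \cite{Lia13,HW16}.

In all these cases the group $\CH_0(X_\C)$ is supported on a curve. By Mumford's theorem \cite{Mum68} this fails for surfaces with $p_g>0$, and much less is known for them. Ieronymou \cite{Ier21} treats K3 surfaces assuming a conjecture on their rational points. Gazaki and Love \cite{GL24} prove the $\ell$-primary part of the degree $0$ statement for certain K3 surfaces of Kummer type and infinitely many primes $\ell$. Colliot-Th\'el\`ene, Scavia and Skorobogatov \cite{CTSS26} study a consequence of (E) for surfaces dominated by products of hyperelliptic curves.

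In this paper we prove the full conjecture for a series of surfaces with $p_g>0$.

\subsection{Surfaces of general type}
Let $n\geq 3$ be odd and let $m\geq 1$. For monic polynomials $f$ and $g$ with integer coefficients, of degrees
\[ \deg f=n \quad\text{and}\quad \deg g=2nm-1, \]
and for $t\in\Z$, consider the affine surface
\begin{equation}\label{family}
y^2+y=f(x)+g(z)+t.
\end{equation}
If \eqref{family} is smooth, it has a natural smooth projective compactification $X_t$, see Section~\ref{sec_family}. The surface $X_t$ is simply connected, of geometric genus
\[ p_g=\tfrac14 (n-1)\big(m(n-1)-2\big). \]
It is of general type if $n\geq5$. For $n=3$ it is a K3 surface if $m=2$, and a properly elliptic surface if $m\geq3$.

\begin{thm}\label{main}
For every odd $n\geq3$ and every $m\geq1$, there are polynomials $f,g$ as above such that $X_t$ is smooth and satisfies Conjecture (E) for all $t$ in a set of positive integers of positive density. These surfaces fall into infinitely many isomorphism classes over $\Q$.
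\end{thm}

We know of no earlier example of a surface of general type with $p_g>0$ for which Conjecture (E) has been proved.

Our proof constructs no new global zero-cycles. We show instead that the middle term of \eqref{E} is as small as possible. The method does not apply to varieties for which that group is larger.

\subsection{Zero-cycles over $\Q_p$}
Let $\CX$ be a regular scheme which is projective and flat of relative dimension $2$ over $\Z_p$. Let $Y$ be its special fiber and $U\subset Y$ the smooth locus.

\begin{defn}\label{admissible}
The model $\CX$ is \emph{admissible} if $Y$ is normal and geometrically integral, and
\begin{itemize}
\item[(A1)] $U_{\overline{\F}_p}$ has no non-trivial connected abelian \'etale cover,
\item[(A2)] $H^0(U,\Omega^1_U)=0$,
\item[(A3)] if $p=2$, then $Y$ is smooth and the Cartier operator fixes no non-zero element of $H^0(Y,\Omega^2_Y)$.
\end{itemize}
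\end{defn}

Let $A_0\subset\CH_0$ denote the subgroup of classes of degree $0$.

\begin{thm}\label{local}
If a surface $X$ over $\Q_p$ is the generic fiber of an admissible model, then $A_0(X)$ is divisible.
\end{thm}

For smooth models, divisibility by integers prime to $p$ follows from Saito and Sato \cite{SS10}. Divisibility by $p$ was proved in \cite{GL24} for odd $p$ and Kummer surfaces of products of elliptic curves with good reduction, at most one of which is supersingular. The idea of controlling the $p$-part by thickenings of the special fiber is due to Kerz, Esnault and Wittenberg \cite{KEW16} and was developed by L\"uders \cite{Lud18}.

We prove Theorem~\ref{local} by attaching differential forms on $Y$ to a character of $\CH_0(X)$. For the characters defined by Brauer classes, such forms are given by Kato's refined Swan conductor \cite{Kat89}. They were related to the evaluation on points by Bright and Newton \cite{BN23}, and to ordinary reduction by Pagano \cite{Pag23}. Brauer classes at primes of nodal reduction are treated in \cite{CTSk13,HVA13}. Definition~\ref{admissible} is modelled on the hypotheses of these papers. Since we cannot assume that a character comes from a Brauer class, we construct the forms directly from rational equivalences.

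The condition on the Cartier operator cannot be dropped. Pagano \cite{Pag21} found a K3 surface with good ordinary reduction at $2$ and a Brauer class of order $2$ which is not constant on $X(\Q_2)$.

\subsection{Application: Surfaces in $\p^3$}
Let $F\in\Z[x_0,\dots,x_3]$ be a form of degree $d\geq4$, and let $X\subset\p^3_\Q$ be its zero locus. Let $\operatorname{disc}(F)$ be the discriminant, normalized to be a primitive integer polynomial in the coefficients.

\begin{thm}\label{P3}
Assume that
\begin{itemize}
\item[(i)] $\operatorname{disc}(F)$ is odd and squarefree,
\item[(ii)] the reduction of $X$ modulo $2$ has no non-zero $2$-form fixed by the Cartier operator,
\item[(iii)] $X$ has a zero-cycle of degree $1$, and $X(\R)$ is connected.
\end{itemize}
Then $X$ satisfies Conjecture (E).
\end{thm}

For a quartic, condition (ii) says that the coefficient of $x_0x_1x_2x_3$ in $F$ is even.

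\subsection{Plan of the paper}
Section~\ref{sec_prelim} expresses a character of $\CH_0(X)$ through local intersection symbols and defines its level. In Section~\ref{sec_level} we show that every character has level $1$. Section~\ref{sec_one} determines these characters and completes the proof of Theorem~\ref{local}. Theorems~\ref{main} and~\ref{P3} are proved in Section~\ref{sec_global}.

\section{Preliminaries}\label{sec_prelim}
\subsection{Notation}
In Sections \ref{sec_prelim}--\ref{sec_one} we fix an admissible model $\CX$ over $\Z_p$ with generic fiber $X$, a very ample line bundle $\CO(1)$ on $\CX$, a prime $\ell$, and a homomorphism
\[ \chi:\CH_0(X)\to\Z/\ell . \]
Our goal is to show that $\chi$ is a multiple of the degree.

A \emph{curve} $\CC\subset\CX$ is the zero scheme of a section of some $\CO(N)$ which does not vanish identically on $Y$. It is flat over $\Z_p$. We write $\CC_j=\CC\otimes\Z/p^j$ and $C=\CC_1$. The first Chern class on the generic fiber, followed by $\chi$, is a homomorphism
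\[ \chi_\CC:\Pic(\CC)\to\Z/\ell . \]
For $N\gg0$, every section of $\CO_Y(N)$ lifts to $\CX$.

When a closed point $x\in Y$ is fixed, we write $R=\CO_{\CX,x}$ and $\Rb=R/p$. We let $\m\subset R$ be the maximal ideal and $\Tr$ the trace from $k(x)$ to $\F_p$. If $x\in U$, then $\Rb$ is regular, hence factorial, and \emph{coordinates} at $x$ are elements $u,v$ with $\m=(p,u,v)$.

\subsection{Intersection symbols}
A \emph{regular pair} at $x$ is a pair $a,b\in R\setminus pR$ such that $R/(p,a,b)$ has finite length. Since $\Z_p$ is henselian,
\[ Z(a,b)=\Spec R/(a,b) \]
is a closed subscheme of $\CX$, finite and flat over $\Z_p$. It is a Cartier divisor on any curve $\CC$ with local equation $b$ at $x$. We define
\[ [a,b]=\chi\big([Z(a,b)_{\Q_p}]\big)=\chi_\CC\big(\CO_\CC(Z(a,b))\big). \]
The symbol $[a,b]$ depends only on the ideal $(a,b)$, and
\[ [aa',b]=[a,b]+[a',b]. \]
These are the relations of a Mennicke symbol \cite{BMS67}. We use them freely.

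\begin{lemma}\label{generation}
The group $\CH_0(X)$ is generated by the cycles of regular pairs at points of $U$.
\end{lemma}
\begin{proof}
The closure of a closed point of $X$ is $\Spec R/I$ for some $x\in Y$, with $R/I$ finite and flat over $\Z_p$. We show that the cycle of any such ideal $I$ is a combination of cycles of regular pairs, by induction on the minimal number $\mu$ of generators. The case $\mu=2$ is clear.

Let $\mu\geq3$. By prime avoidance there is a regular pair $a,b$ which is part of a minimal system of generators of $I$. Let $J=((a,b):I)$. The ring $R$ is regular and $R/I$ is Cohen--Macaulay of codimension $2$. By linkage \cite{PS74}, the ring $R/J$ is Cohen--Macaulay of dimension $1$, the ideal $J$ has at most $\mu-1$ generators, and the cycles of $I$ and $J$ add up to the cycle of $(a,b)$. In particular $R/J$ is finite and flat over $\Z_p$, and the induction applies.

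Now let $Z=Z(a,b)\subset\CC$ be supported at a singular point of $Y$. For $N\gg0$, choose sections of $\CO_\CC(Z)(N)$ and $\CO_\CC(N)$ which vanish neither at a generic point of $C$ nor at a point of $C\setminus U$. Then $Z$ is linearly equivalent to the difference of their zero schemes. Both are disjoint unions of subschemes defined by regular pairs at points of $U$.
\end{proof}

\subsection{The level of a character}
We say $\chi$ has \emph{level} $j\geq1$ if, for every curve $\CC$, the map $\chi_\CC$ factors through the surjection
\[ \Pic(\CC)\to\Pic(\CC_j). \]
In this case $[a,b]$ depends only on $a$ and $b$ modulo $p^j$.

\begin{lemma}\label{start}
The character $\chi$ has level $1$ if $\ell\neq p$, level $2$ if $\ell=p$ is odd, and level $3$ if $\ell=p=2$.
\end{lemma}
\begin{proof}
Let $(i,j)$ be $(1,1)$, $(1,2)$, $(2,3)$ in the three cases. Let $\widehat{\CO}$ be the structure sheaf of the $p$-adic completion of $\CC$. By Grothendieck's existence theorem $\Pic(\CC)=H^1(C,\widehat{\CO}^{\times})$, so the kernel of $\Pic(\CC)\to\Pic(\CC_j)$ is the image of $H^1(C,1+p^j\widehat{\CO})$. Since $\widehat{\CO}$ is complete and has no $p$-torsion, the $\ell$-th power map
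\[ 1+p^i\widehat{\CO}\to1+p^j\widehat{\CO} \]
is an isomorphism. Hence the kernel lies in $\ell\Pic(\CC)$.
\end{proof}

\section{Lowering the level}\label{sec_level}
\subsection{Overview}
Throughout this section $\ell=p$. We assume that $\chi$ has level $j+1$ for some $j\geq1$, and we set $\eps=p^j$. Consider the following condition.

\vspace{6pt}
\noindent{\bf Condition $(I_j)$.} For every closed point $x\in U$ with $k(x)\neq\F_2$, all coordinates $u,v$ at $x$, and all $t,r\in R$,
\[ [u+\eps t,\,v+pr]-[u,\,v+pr]=[u+\eps t,\,v]-[u,\,v]. \]

\begin{prop}\label{hyperbola}
Condition $(I_j)$ holds if $p$ is odd and $j=1$, and if $p=2$ and $j=2$.
\end{prop}

\begin{prop}\label{lower}
If $(I_j)$ holds, then $\chi$ has level $j$.
\end{prop}

\begin{prop}\label{two}
Condition $(I_j)$ holds if $p=2$ and $j=1$.
\end{prop}

Together with Lemma~\ref{start}, the three Propositions show that $\chi$ has level $1$. Hypothesis (A2) is used for Proposition~\ref{lower}, and (A3) for Proposition~\ref{two}.

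\subsection{The leading term on a curve}
Let $\CC$ be a curve. The map $h\mapsto1+\eps h$ gives an exact sequence
\[ H^1(C,\CO_C)\to\Pic(\CC_{j+1})\to\Pic(\CC_j)\to0. \]
Hence $\chi_\CC$ induces a linear form $\lambda_\CC$ on $H^1(C,\CO_C)$, and $\chi$ has level $j$ if and only if all $\lambda_\CC$ vanish. By Serre duality, $\lambda_\CC$ is a section $\beta_\CC$ of the dualizing sheaf $\omega_C$, which is invertible.

Let $a,b$ be a regular pair at $x$, with $b$ a local equation of $\CC$. On $\CC_{j+1}$ the divisor $Z(a+\eps t,b)-Z(a,b)$ has the local equation $1+\eps t/a$. Its class is the image of the principal part of $t/a$ at $x$, viewed in $H^1(C,\CO_C)$. Therefore
\begin{equation}\label{leading}
[a+\eps t,b]-[a,b]=\Tr\Res_x\Big(\frac{t}{a}\,\beta_\CC\Big).
\end{equation}
In particular, the left side is additive in $t$ and vanishes for $t\in(p,a,b)$.

\subsection{Proof of Proposition \ref{hyperbola}}
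If $t\in\m$, both sides of $(I_j)$ vanish. Since $k(x)\neq\F_2$, every element of $\m$ is a sum of two units. We may therefore assume that $t$ and $r$ are units. Set
\[ \sigma=-\eps t,\quad \tau=-pr,\quad u'=u-\sigma,\quad v'=v-\tau. \]
We have to show
\begin{equation}\label{square}
[u',v']=[u',v]+[u,v']-[u,v].
\end{equation}
The hyperbola $uv=\sigma\tau$ agrees with the pair of axes modulo $p^{j+1}$. Hence, whenever $a,uv$ is a regular pair,
\begin{equation}\label{axes}
[a,uv-\sigma\tau]=[a,v]+[a,u].
\end{equation}
We choose $a$ so that it meets the hyperbola only at the point $u'=v'=0$.

\vspace{6pt}
\noindent{\bf Case $p$ odd.} Let $a=(\tau u'+\sigma v')/p$. Then $uv-\sigma\tau=u'v'+pa$, so the left side of \eqref{axes} is $2[u',v']$. Since $pa=\tau u+\sigma v-2\sigma\tau$, the right side is
\[ [u-2\sigma,v]+[u,v-2\tau]=2[u',v]+2[u,v']-2[u,v], \]
by the additivity in \eqref{leading}. Dividing by $2$ gives \eqref{square}.

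\vspace{6pt}
\noindent{\bf Case $p=2$.} Write $\sigma=4\sigma_0$ and $\tau=2\tau_0$, and let $a=\tau_0^2u'-\sigma_0v'(v'-\tau)$. Then
\[ \tau_0^2(uv-\sigma\tau)=va+\sigma_0v'^3, \]
so the left side of \eqref{axes} is $3[u',v']$. Moreover,
\[ (a,v)=(u-3\sigma,\,v),\qquad (a,u)=(u,\,v^2-3\tau v+3\tau^2). \]
Modulo $8$ we have $u-3\sigma\equiv u'$ and $v(v^2-3\tau v+3\tau^2)\equiv v'^3$. The right side of \eqref{axes} is thus $[u',v]+3[u,v']-[u,v]$. As the symbols lie in $\Z/2$, we obtain \eqref{square}. \qed

\subsection{Proof of Proposition \ref{lower}}
We assume $(I_j)$. We will assemble the leading terms \eqref{leading} into residue maps on rational $1$-forms, in the manner of Parshin's residues on a surface \cite{Par76}. Their reciprocity law will force them to vanish.

\subsubsection{Independence of the lift}
Fix a closed point $x\in U$.

\begin{lemma}\label{squarefree}
Let $a,b\in\Rb$ be coprime non-units. Then $b+ra$ is squarefree for some $r\in\Rb$.
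\end{lemma}
\begin{proof}
Let $u,v$ be coordinates, $\partial=\partial/\partial u$ and $h=b/a$. After replacing $b$ by $b+ua$ if necessary, $\partial h\neq0$. Let $q_1,\dots,q_k$ be the primes of $\Rb$ which do not divide $a$ and along which $\partial h$ vanishes. Choose a non-zero non-unit $c$ divisible by no $q_i$, and let $r=c^{p\nu}$ with $\nu\geq1$.

A repeated prime factor of $b+ra$ does not divide $a$. Since $\partial r=0$, it is some $q_i$, and $h\equiv-c^{p\nu}$ modulo $q_i$. For each $i$ this holds for at most one $\nu$.
\end{proof}

\begin{lemma}\label{independent}
For every regular pair $a,b$ at $x$, the number $[a+\eps t,b]-[a,b]$ depends only on the images of $a,b,t$ in $\Rb$.
\end{lemma}
\begin{proof}
By \eqref{leading} we only need to vary the lift of $b$. We may assume $a,b\in\m$. Two lifts are local equations of curves $\CC,\CC'$ with the same special fiber $C$. By $(I_j)$ and \eqref{leading}, the section $\beta_\CC-\beta_{\CC'}$ vanishes at almost all smooth closed points of $C$. If $b$ is squarefree in $\Rb$, then $C$ is reduced near $x$. Hence $\beta_\CC=\beta_{\CC'}$ near $x$, which proves the claim in this case.

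In general, since $p^{j+1}$ divides $\eps^2$,
\[ [a+\eps t,b+ra^2]=[a+\eps t,b+r\eps^2t^2]=[a+\eps t,b]. \]
Also $[a,b+ra^2]=[a,b]$. We conclude by Lemma~\ref{squarefree}, applied to $a^2$ and $b$.
\end{proof}

From now on $a,b,t,r$ denote elements of $\Rb$. Let $b\neq0$, and let $h\in k(Y)$ have no pole along a prime factor of $b$. Write $h=t/a$ with $a$ coprime to $b$, and define by means of arbitrary lifts
\[ \res(h;b)=\res_x(h;b)=[a+\eps t,b]-[a,b]. \]
By \eqref{leading}, this is additive in $h$ and depends only on the principal part at $x$ of the restriction of $h$ to $b=0$. We have
\begin{align}
\res(h;bb')&=\res(h;b)+\res(h;b'), \label{R1}\\
\res(t/a;\,b+ra)&=\res(t/a;\,b)-\res(rt/b;\,a). \label{R2}
\end{align}
The second relation follows from $[a+\eps t,b+ra]=[a+\eps t,b-\eps rt]$. In particular,
\begin{equation}\label{R3}
\res(t/a;\,b)\ \text{ depends only on $b$ modulo $a^2$.}
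\end{equation}

\subsubsection{Symbols along a prime}
Let $q$ be a prime element of $\Rb$, let $h=t/a\in k(Y)$, and let $g$ be a unit of the discrete valuation ring $\Rb_{(q)}$. Choose $b,b'\in\Rb$ coprime to $a$ such that, locally at each prime factor $q'$ of $a$,
\[
b/b'\equiv\begin{cases} g & \text{if } q'=q\\ 1&\text{if } q'\neq q\end{cases}\pmod{a^2}.
\]
Here primes are taken up to units. We set
\[ (h,g)_q=\res(h;b)-\res(h;b'). \]
By \eqref{R1} and \eqref{R3} this is independent of all choices. It is additive in $h$ and multiplicative in $g$. It depends only on $g$ modulo $a^2\Rb_{(q)}$, and it vanishes if $h$ has no pole along $q$. For any $b,b'$ coprime to $a$,
\begin{equation}\label{sum}
\sum_{q\mid a}(h,b/b')_q=\res(h;b)-\res(h;b').
\end{equation}

\begin{lemma}\label{pole}
Let $e\in\Rb$ be non-zero, and let $h_1,h_2\in k(Y)$ have no pole along a prime factor of $e$. Then
\[ \sum_{q\mid e}(h_1/e,\,1+h_2e)_q=-\res(h_1h_2;e). \]
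\end{lemma}
\begin{proof}
We may assume $e$ is not a unit. Write $h_1=t/a$ and $h_2=t'/a'$ with $a,a'$ coprime to $e$. The element $b=a^2a'+e$ is coprime to $ae$. Let $r=at'$. Then $(b+rae)/b$ is congruent to $1$ modulo $a^2$ at the primes dividing $a$, and to $1+h_2e$ modulo $e^2$ at the primes dividing $e$. By \eqref{sum} and \eqref{R2}, the sum in the Lemma is
\[ \res\Big(\frac{t}{ae};\,b+rae\Big)-\res\Big(\frac{t}{ae};\,b\Big)=-\res(rt/b;a)-\res(rt/b;e). \]
The function $rt/b$ restricts to $0$ on $a=0$, and to $h_1h_2$ on $e=0$.
\end{proof}

\begin{lemma}\label{steinberg}
If $g$ and $1-g$ are units in $\Rb_{(q)}$, then for all $h\in k(Y)$,
\[ (hg,\,g)_q+(h(1-g),\,1-g)_q=0. \]
\end{lemma}
\begin{proof}
Write $h=t/a$ with $q\mid a$. The left side depends only on $g$ modulo $a^2\Rb_{(q)}$. We may therefore assume that at every other prime factor of $a$ we have $g\equiv w^p$ modulo $a^2$, where $w$ and $1-w$ are units. Then $g$ and $1-g$ are both $p$-th powers modulo $a^2$ there. These primes contribute nothing to the sums below.

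Write $g=b_0/e$ and $1-g=b_1/e$ with $b_0,b_1,e$ pairwise coprime. All three are coprime to $a$. By \eqref{sum},
\[ (h,1-g)_q=\res(h;b_1)-\res(h;e). \]
Next we apply \eqref{sum} to $hg=hb_0/e$ and to
\[ \gamma=\frac{-g}{1-g}=-\frac{b_0}{b_1}=1-\frac{e}{b_1}. \]
Since $b_0\equiv-b_1$ modulo $e$, the primes dividing $e$ contribute $-\res(h;e)$ by Lemma~\ref{pole}. The function $hg$ restricts to $0$ on $b_0=0$, and to $h$ on $b_1=0$. Hence
\[ (hg,\gamma)_q-\res(h;e)=-\res(h;b_1). \]
We find $(hg,\gamma)_q+(h,1-g)_q=0$. As $-1$ is a $p$-th power, this is the claim.
\end{proof}

The next Lemma is a variant of the presentation of differential forms in \cite[Lemma 4.2]{BK86}.

\begin{lemma}\label{rho}
Let $A=\Rb_{(q)}$. There is a homomorphism
\[ \rho_x:\Omega^1_{k(Y)}/\Omega^1_A\to\F_p \]
with $\rho_x(h\dlog g)=(h,g)_q$ for all $h\in k(Y)$ and $g\in A^\times$.
\end{lemma}
\begin{proof}
Define a map $D$ from $A^\times$ to the $A$-module $\Hom(k(Y)/A,\F_p)$ by
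\[ D(g)(h)=(hg,g)_q. \]
Then $D(gg')=gD(g')+g'D(g)$, and $D(g)+D(1-g)=0$ by Lemma~\ref{steinberg}. Applying the second relation to $g/(g+g')$ gives
\[ D(g+g')=D(g)+D(g') \]
whenever $g$, $g'$ and $g+g'$ are units. The residue field of $A$ is infinite. Hence $D$ extends to a derivation of $A$ by $D(y)=D(y+g)-D(g)$, where $g$ is a general unit. The induced map on $\Omega^1_A\otimes_A(k(Y)/A)$ is $\rho_x$.
\end{proof}

\subsubsection{The global argument}
Let $\CC$ be a curve. By Poonen's Bertini theorem \cite{Poo04} there is a smooth hypersurface section $H\subset Y$ which lies in $U$ and is not a component of $C$. It is connected, hence irreducible. Let $\eta$ be its generic point, let $A=\CO_{Y,\eta}$, and consider the sheaf
\[ \CQ=\varinjlim_n\ \Omega^1_Y(nH)/\Omega^1_Y . \]
Each closed point $x\in H$ gives a map $\rho_x$ on $\CQ_\eta=\Omega^1_{k(Y)}/\Omega^1_A$.

\vspace{6pt}
\noindent\emph{Claim 1.} The map $\rho_x$ vanishes on the stalk $\CQ_x\subset\CQ_\eta$.

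Let $q$ be a local equation of $H$. The stalk is spanned by the forms $(t/q^n)\dlog g$ with $t\in\Rb$ and $g\in\Rb^\times$. These are killed by \eqref{sum}.

\vspace{6pt}
\noindent\emph{Claim 2.} For $h\in k(Y)$ and $g\in A^\times$, we have $\sum_{x\in H}\rho_x(h\dlog g)=0$.

After changing $h$ by an element of $A$, we may assume by the Chinese remainder theorem that $h$ is regular at the points of $Y\setminus U$. Choose sections $s,s'$ of $\CO_Y(N)$, $N\gg0$, which vanish identically on neither $H$ nor a polar curve of $h$. We require that $s/s'$ agree to high order with $g$ along $H$, and with $1$ along the other polar curves. By \eqref{sum}, for every closed point $x\in U$,
\[
\res_x(h;s)-\res_x(h;s')=\begin{cases}\rho_x(h\dlog g)&\text{if } x\in H,\\ 0&\text{otherwise.}\end{cases}
\]
The principal parts of a rational function on the curve $s=0$ sum to zero in its $H^1(\CO)$. By \eqref{leading}, applied to a lift of $s$, we have $\sum_x\res_x(h;s)=0$. The same holds for $s'$, and Claim 2 follows.

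\vspace{6pt}
By the two claims, $(\rho_x)_{x\in H}$ defines a linear form on
\[ \operatorname{Coker}\Big(\CQ_\eta\to\bigoplus_{x\in H}\CQ_\eta/\CQ_x\Big)=H^1(Y,\CQ). \]
By Serre vanishing this group injects into $H^2(Y,\Omega^1_Y)$. Since $Y$ is normal, the dual of the latter group is
\[ \Hom(\Omega^1_Y,\omega_Y)=H^0(U,T_U\otimes\Omega^2_U)=H^0(U,\Omega^1_U), \]
which vanishes by (A2). Hence $\rho_x=0$ for all $x\in H$.

Let $x\in C\cap H$, and let $b$ and $q$ be local equations of $C$ and $H$. By \eqref{sum},
\[ \res_x(t/q^n;b)=\rho_x\big((t/q^n)\dlog b\big)=0. \]
Thus $\lambda_\CC$ kills all principal parts at points of $C\cap H$. These span $H^1(C,\CO_C)$ because $C\setminus H$ is affine. Hence $\lambda_\CC=0$. \qed

\subsection{Proof of Proposition \ref{two}}
Let $p=2$ and let $\chi$ have level $2$. By (A3) we have $U=Y$. For a regular pair $a,b\in R$ and $t,r\in R$, set
\[ \Delta(a,b;t,r)=[a+2t,b+2r]-[a+2t,b]-[a,b+2r]+[a,b]. \]
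We show that $\Delta$ is given by a $2$-form which is fixed by the Cartier operator.

\subsubsection{The $2$-form}
Let $u,v$ be coordinates at $x$. The ideals $(u+2t,v+2r)$ of $R/4$ form a principal homogeneous space under the tangent space $T_xY$. This space does not depend on the coordinates, and the symbol is a function $\phi$ on it. By \eqref{leading}, applied in all coordinate systems, $\phi$ is additive up to a constant on every affine $k(x)$-line.

It follows that $\delta(t,r)=\Delta(u,v;t,r)$ is a bi-additive function of $t,r\in k(x)$, and that $t\mapsto\delta(t,ct)$ is additive for every $c$. The second property gives $\delta(t,c)=\delta(1,ct)$. Hence there is a unique $g_x\in k(x)$ with
\begin{equation}\label{alpha}
\Delta(u,v;t,r)=\Tr(g_x\,tr).
\end{equation}
Let $\alpha_x=g_x\,du\wedge dv$. The second difference of $\phi$ in the directions $\xi,\xi'\in T_xY$ is $\Tr\alpha_x(\xi,\xi')$. So $\alpha_x$ is independent of the coordinates.

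\begin{lemma}\label{form}
There is a form $\alpha\in H^0(Y,\Omega^2_Y)$ with value $\alpha_x$ at every closed point $x$. If $a,b$ is a regular pair and $b$ is squarefree in $\Rb$, then
\begin{equation}\label{groth}
\Delta(a,b;t,r)=\Tr\Res_x\begin{bmatrix}tr\,\alpha\\ a,\ b\end{bmatrix},
\end{equation}
where the bracket is Grothendieck's residue symbol.
\end{lemma}
\begin{proof}
Let $s,r\in H^0(\CX,\CO(N))$, and let $\CC,\CC'$ be the curves defined by $s$ and $s+2r$. By adjunction,
\[ \theta_r=\beta_{\CC'}-\beta_\CC \]
is a section of $\Omega^2_Y(N)|_C$. By \eqref{leading} and \eqref{alpha}, its value at a smooth closed point $x\in C$ is $r(x)\alpha_x$.

Suppose $C$ is reduced. Then $r'\theta_r=r\theta_{r'}$ for all $r,r'$. Since the sections $r$ have no common zero, there is a section of $\Omega^2_Y|_C$ with value $\alpha_x$ at all smooth closed points. For $N\gg0$ it extends uniquely to a form $\alpha_C\in H^0(Y,\Omega_Y^2)$. If $C_1,C_2$ are distinct smooth hypersurface sections of large degree, uniqueness gives
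\[ \alpha_{C_1}=\alpha_{C_1\cup C_2}=\alpha_{C_2}. \]
Every closed point lies on such a section \cite{Poo04}. This proves the first claim.

For arbitrary $C$ we now have $\theta_r=r\alpha|_C$ on the open set where $C$ is reduced. Equation \eqref{groth} follows from \eqref{leading}.
\end{proof}

\subsubsection{The Cartier operator}
Let $u,v$ be coordinates at $x$, and expand
\[ \alpha=\sum_{i,k\geq0}g_{ik}\,u^iv^k\,du\wedge dv,\qquad g_{ik}\in k(x). \]
Every symbol $[a^2,b]$ vanishes in $\Z/2$. Using this, we find
\begin{align*}
\Delta(u^2,\,v-u;\,-1,\,u)&=[u^2-2,\,v^2-2],\\
\Delta(u^2,\,v^2+u^3;\,-1,\,-1-u)&=[u^2-2,\,v^2-2]+[u^2-2,\,v^2+2u],\\
\Delta(v^2,\,u^2+v^3;\,u,\,uv-1)&=[v^2+2u,\,u^2-2]+[v^2+2u,\,u(u-2v)].
\end{align*}
The last symbol is $[v^2,u]+[v^2+4v,u-2v]$, which vanishes because $\chi$ has level $2$. Hence the three left sides sum to zero. By \eqref{groth} they are
\[ \Tr g_{00},\qquad \Tr(g_{11}+g_{01}),\qquad \Tr g_{01}. \]
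We conclude that $\Tr(g_{11}^{1/2}-g_{00})=0$.

Let $\mathsf{C}$ be the Cartier operator. The value of $\mathsf{C}\alpha-\alpha$ at $x$ is
\[ (g_{11}^{1/2}-g_{00})\,du\wedge dv. \]
Multiplying $u$ by a unit rescales this coefficient by an arbitrary element of $k(x)^\times$, and its trace remains zero. Hence $\mathsf{C}\alpha=\alpha$. By (A3) we have $\alpha=0$, and \eqref{alpha} gives $(I_1)$. \qed

\section{Characters of level one}\label{sec_one}
\subsection{Overview}
By Lemma~\ref{start} and Section~\ref{sec_level}, the character $\chi$ has level $1$ for every prime $\ell$. We descend it to the special fiber and apply class field theory.

\subsection{Specialization}
The symbol $[a,b]$ now depends only on the images of $a$ and $b$ in $\Rb$. For a closed point $x\in U$ with coordinates $u,v$, set $\overline{\chi}(x)=[u,v]$. We extend $\overline\chi$ linearly to the group $Z_0(U)$ of zero-cycles.

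\begin{lemma}\label{length}
For every regular pair $a,b$ at $x\in U$,
\[ [a,b]=\operatorname{length}\big(\Rb/(a,b)\big)\cdot\overline{\chi}(x). \]
\end{lemma}
\begin{proof}
We work in $\Rb$ and use induction on the length. We may assume $a,b$ are not units, and that $a$ divides $b$ in the discrete valuation ring $\Rb/v$. Write $b=ra+vb'$. Then $[a,b]=[a,v]+[a,b']$, and the lengths add up in the same way. We have $(a,v)=(u^k,v)$ for some $k\geq1$, and the induction hypothesis applies to $(a,b')$.
\end{proof}

\begin{lemma}\label{relations}
Let $D\subset Y$ be an integral closed curve contained in $U$, and let $\varphi\in k(D)^\times$. Then $\overline{\chi}(\operatorname{div}\varphi)=0$.
\end{lemma}
\begin{proof}
Choose a curve $\CC$ with special fiber $C=D+D'$, where $D'\subset U$ does not contain $D$. Extend $\varphi$ by $1$ on $D'$, and write its Cartier divisor on $C$ as a difference of effective Cartier divisors. Lifting local equations, we obtain divisors $Z_1,Z_2$ on $\CC$ which are sums of divisors of regular pairs. The line bundle $\CO_\CC(Z_1-Z_2)$ is trivial on $C$, so $\chi_\CC$ vanishes on it. By Lemma~\ref{length}, its value is $\overline{\chi}(\operatorname{div}\varphi)$.
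\end{proof}

\subsection{Proof of Theorem \ref{local}}
Let $G$ be the quotient of $Z_0(U)$ by the cycles $\operatorname{div}\varphi$ of Lemma~\ref{relations}. We use two results of Ghosh and Krishna, valid for every integral projective surface $Y$ with isolated singularities over a finite field \cite[Lemma 2.4 and Theorem 1.2]{GK20}. First, $G$ is the Levine--Weibel Chow group of $Y$. Second, its degree $0$ part is isomorphic to the kernel of
\[ \pi_1^{\rm ab}(U)\to\operatorname{Gal}(\overline{\F}_p/\F_p). \]
For smooth $Y$ this is the theorem of Kato and Saito \cite{KS83}.

The kernel vanishes by (A1), and $U$ has a zero-cycle of degree $1$ by the Lang--Weil estimates. Hence the degree is an isomorphism $G\cong\Z$, and $\overline{\chi}=c\cdot\deg$ for some $c\in\Z/\ell$. By Lemmas~\ref{generation} and~\ref{length}, also $\chi=c\cdot\deg$.

Thus every homomorphism $\CH_0(X)\to\Z/\ell$ vanishes on $A_0(X)$, and $A_0(X)\subset\ell\,\CH_0(X)$. Since $\CH_0(X)/A_0(X)$ is torsion-free, $A_0(X)=\ell A_0(X)$ for every prime $\ell$. \qed

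\section{Surfaces over $\Q$}\label{sec_global}
\subsection{Overview}
We first reduce Conjecture (E) to the existence of admissible models. We then verify (A1) and (A2) for hypersurfaces with one node, which gives Theorem~\ref{P3}. For Theorem~\ref{main} we choose $f$ and $g$ with rational critical points. The discriminant of the pencil \eqref{family} then splits into linear factors, and an elementary sieve applies.

\subsection{A criterion}
\begin{prop}\label{criterion}
Let $X$ be a smooth projective geometrically connected surface over $\Q$ with a zero-cycle $z$ of degree $1$. Assume that $X(\R)$ is connected, and that $X_{\Q_p}$ has an admissible model for every $p$. Then $X$ satisfies Conjecture (E).
\end{prop}
\begin{proof}
By Theorem~\ref{local}, the degree identifies $\CH_0(X_{\Q_p})/n$ with $\Z/n$ for all $p$ and $n$. By \cite{CTI81}, the real factor of $\CH_{0,\mathbb{A}}(X)$ is the $\F_2$-vector space on the connected components of $X(\R)$. Hence
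\[ \widehat{\CH_{0,\mathbb{A}}(X)}=\prod_p\widehat{\Z}\times\Z/2. \]
An element $(d_v)$ pairs with $\gamma\in\Br(\Q)$ to $\sum_v d_v\operatorname{inv}_v(\gamma)$. Suppose it is orthogonal to $\Br(X)$. By \eqref{cft}, all $d_p$ are equal to a single $d\in\widehat{\Z}$, and $d_\infty\equiv d$ modulo $2$. Then $(d_v)$ is the image of $d\cdot z$.
\end{proof}

\subsection{Fibers with one node}
In the next two Lemmas we work over $k=\overline{\F}_p$. A \emph{node} is a non-degenerate double point. Nodes are only allowed when $p$ is odd.

\begin{lemma}\label{A1}
Let $Y$ be a simply connected projective surface which is smooth except for at most one node. Then (A1) holds.
\end{lemma}
\begin{proof}
Consider a connected cyclic \'etale cover of $U$ of prime degree. It does not extend to an \'etale cover of $Y$. The local fundamental group of a node is $\Z/2$. Hence the cover has degree $2$ and is ramified along the exceptional curve $E$ of the minimal resolution. Then $E$ is divisible by $2$ in the Picard group, which contradicts $E^2=-2$.
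\end{proof}

Let $k[x_0,\dots,x_3]$ be graded by positive weights $w_0=1,w_1,w_2,w_3$. Let $F$ be homogeneous of degree $d$ with $2d\geq\sum w_i$. Let $S$ be the quotient by $F$, and $V=\Spec S$.

\begin{lemma}\label{A2}
Assume that $V\setminus\{0\}$ is smooth along $x_0=0$, and that the surface $V\cap\{x_0=1\}$ is smooth except for at most one node. Then the smooth locus $V^\circ$ carries no non-zero $1$-form of weight $0$.
\end{lemma}
\begin{proof}
On $V^\circ$ we have the graded exact sequence
\[ 0\to\CO(-d)\xrightarrow{\ dF\ }\bigoplus_i\CO(-w_i)\to\Omega^1\to0. \]
The ring $H^0(V^\circ,\CO)=S$ has no elements of negative weight. A non-zero form of weight $0$ therefore gives a non-zero class $\xi\in H^1(V^\circ,\CO)$ of weight $-d$, killed by all $\partial F/\partial x_i$. As $S$ has depth $3$, we have $H^1(V\setminus\{0\},\CO)=0$. This settles the case without a node.

Otherwise, let $\mathfrak{p}$ be the ideal of the singular locus, so $S/\mathfrak{p}=k[x_0]$. By the same vanishing, $H^1(V^\circ,\CO)=H^2_{\mathfrak{p}}(S)$ injects into its localization at $x_0$. There the partial derivatives generate $\mathfrak{p}$. Hence $\xi$ lies in
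\[ \Hom_S\big(S/\mathfrak{p},H^2_{\mathfrak{p}}(S)\big)=\Ext^2_S(S/\mathfrak{p},S). \]
The canonical modules of $S$ and $k[x_0]$ are $S(d-\sum w_i)$ and $k[x_0](-1)$. By duality, the $\Ext$ module is concentrated in weights at least
\[ 1+d-\textstyle\sum w_i>-d. \]
This is a contradiction.
\end{proof}

\begin{proof}[Proof of Theorem \ref{P3}]
Let $\CX\subset\p^3_{\Z_p}$ be defined by $F$. It is smooth if $p\nmid\operatorname{disc}(F)$. Otherwise $p$ is odd and divides $\operatorname{disc}(F)$ exactly once. By Poonen and Stoll \cite{PSt25}, the scheme $\CX$ is then regular and $Y$ has a single singular point, which is a node.

In both cases $Y$ is normal and geometrically integral. It is geometrically simply connected by the Lefschetz theorem \cite[XII, 3.5]{SGA2}. Lemmas~\ref{A1} and~\ref{A2} give (A1) and (A2), and (A3) holds by assumption. We conclude by Proposition~\ref{criterion}.
\end{proof}

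\subsection{The surfaces $X_t$}\label{sec_family}
\subsubsection{The model}
Let $n,m,f,g,t$ be as in \eqref{family}, and let $n'=2nm-1$. Give $s,z,x,y$ the weights $1,1,2m,nm$, and homogenize \eqref{family} to
\[ F=y^2+s^{nm}y-s^{2nm}\big(f(x/s^{2m})+g(z/s)+t\big). \]
This is a polynomial of degree $2nm$, and
\begin{equation}\label{infinity}
F\equiv y^2-x^n-sz^{n'}\pmod{s^2}.
\end{equation}
The equation $F=0$ defines a family of affine plane curves over the line $\p^1_\Z$ with coordinates $[s:z]$. We compactify each curve in the weighted plane $\p(1,2,n)$, where $x$ and $y$ have weights $2$ and $n$. Since $n$ is odd, this adds one smooth point to every fiber, in every characteristic. We obtain a flat projective morphism
\[ \pi:\CX_t\to\p^1_\Z \]
with geometrically integral fibers and a section $\Sigma$.

The scheme $\CX_t$ is smooth over $\Z$ along $\Sigma$. By \eqref{infinity} it is also smooth along $s=0$. The complement of these two divisors is the affine scheme \eqref{family}. We let $X_t=\CX_t\otimes\Q$.

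Suppose $X_t$ is smooth, and let $\Phi$ be the class of a fiber of $\pi$. Adjunction gives
\[ K_{X_t}=\big((n-2)m-2\big)\Phi+(n-3)\Sigma. \]
This class is big for $n\geq5$, and equals $(m-2)\Phi$ for $n=3$. The forms
\[ x^iz^k\,\frac{dx\wedge dz}{2y+1},\qquad i,k\geq0,\quad 2mi+k\leq(n-2)m-2, \]
are a basis of its sections. This gives the Kodaira dimension and the value of $p_g$ stated in the introduction.

\begin{lemma}\label{model}
The model $\CX_t\otimes\Z_2$ is admissible. For odd $p$, the model $\CX_t\otimes\Z_p$ is admissible if it is regular and its special fiber is smooth except for at most one node.
\end{lemma}
\begin{proof}
For $p=2$ the model is smooth, because the derivative of \eqref{family} with respect to $y$ is $1$ modulo $2$.

Let $Y'\to Y_{\overline{\F}_p}$ be a connected finite \'etale cover. The map $Y'\to\p^1$ is proper and flat with reduced fibers. Its Stein factorization is therefore \'etale over $\p^1$, and its fibers are connected. The fiber of $\pi$ over $s=0$ is the completed curve $y^2=x^n$, which is simply connected. Hence the cover has degree $1$, and Lemma~\ref{A1} gives (A1). The same argument shows that $X_t$ is simply connected.

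By \eqref{infinity}, the cone $V=\{F=0\}$ satisfies the hypotheses of Lemma~\ref{A2} with $x_0=s$. Outside the locus $s=z=0$, which has codimension $2$, the variety $V^\circ$ is a $\mathbb{G}_m$-torsor over $U\setminus\Sigma$. A $1$-form on $U$ thus pulls back to a form of weight $0$ on $V^\circ$, and (A2) follows.

Let $p=2$. The generic fiber of $Y\to\p^1$ is a hyperelliptic curve whose regular differentials are spanned by the $x^i\,dx$ with $i\leq(n-3)/2$. Hence every regular $2$-form on $Y$ is $P(x,z)\,dx\wedge dz$ for a polynomial $P$. The Cartier operator strictly lowers the degree of a non-zero $P$. This proves (A3).
\end{proof}

\subsubsection{The real locus}
\begin{lemma}\label{real}
For $t\gg0$, the manifold $X_t(\R)$ is connected.
\end{lemma}
\begin{proof}
Let $T=t+1/4$. The real points of \eqref{family} are dense in $X_t(\R)$. They form two copies of
\[ W=\{(x,z)\in\R^2\mid f(x)+g(z)\geq-T\}, \]
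glued along the non-empty boundary. Suppose that $T>0$ and that all real critical values of $f$ and $g$ are at least $-T/2$.

Let $(x,z)\in W$. One of $f(x)$ and $g(z)$ is at least $-T/2$, say $f(x)$. On $[z,\infty)$ the polynomial $g$ is at least $\min(g(z),-T/2)$, so we can increase $z$ arbitrarily within $W$. Once $g(z)\geq0$, we can increase $x$ in the same way. Thus every point of $W$ is joined to a quadrant $x,z\gg0$ contained in $W$.
\end{proof}

\subsubsection{The choice of $f$ and $g$}
Let $B=(n-1)(n'-1)$. Note that $B\geq n'\geq n$.

\begin{lemma}\label{polynomials}
There are monic polynomials $f,g$ with integer coefficients, of degrees $n$ and $n'$, such that
\begin{itemize}
\item[(i)] $f'$ and $g'$ have simple rational roots $\xi_i$ and $\zeta_k$ respectively,
\item[(ii)] the $B$ numbers $c_{ik}=f(\xi_i)+g(\zeta_k)+1/4$ are distinct,
\item[(iii)] modulo each prime $p\leq B$, both $f$ and $g$ have $0$ as their only critical point in $\overline{\F}_p$, with critical value $0$.
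\end{itemize}
\end{lemma}
\begin{proof}
For $e\in\{n,n'\}$ and integers $a_1,\dots,a_{e-1}$, define a monic polynomial $P$ by
\[ P(0)=0,\qquad P'(x)=(ex-a_1)\prod_{i\geq2}(x-a_i). \]
For each prime $p\leq B$ we impose the following congruences, modulo a power of $p$ larger than $n'!$. We take $a_i\equiv0$ for $i\geq2$. We take $a_1\equiv0$ if $p\nmid e$, and $a_1\equiv1-e$ if $p\mid e$.

Then $P$ has integer coefficients. Modulo $p$ it is $x^e$ if $p\nmid e$, and $x^e+x^{e-1}$ if $p\mid e$. In both cases $P'$ reduces to a non-zero multiple of a power of $x$, which gives (iii).

Let $f$ and $g$ be polynomials of this form. Over $\C$, the parameters $a_i$ give all monic polynomials without constant term. A general such pair has simple critical points and distinct sums of critical values. The integer parameters satisfying our congruences are Zariski dense, so we can also achieve (i) and (ii).
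\end{proof}

\subsubsection{Proof of Theorem \ref{main}}
Let $f,g$ be as in Lemma~\ref{polynomials}. For odd $p$, equation \eqref{family} reads
\[ (y+\tfrac12)^2=f(x)+g(z)+t+\tfrac14. \]
If $p\leq B$, its reduction is smooth for $t\equiv0$ modulo $p$, by (iii). If $p>B$, then $\xi_i$, $\zeta_k$ and $c_{ik}$ are $p$-integral. The singular points modulo $p$ are the points $x=\xi_i$, $y=-\frac12$, $z=\zeta_k$ for which $t+c_{ik}\equiv0$. As there are only $B$ numbers $c_{ik}$, some residue class of $t$ again gives smooth reduction.

Let $\mathcal{S}$ be the finite set of odd primes which are at most $B$, or modulo which two of the $\xi_i$, two of the $\zeta_k$, or two of the $c_{ik}$ coincide. We consider the positive integers $t$ such that
\begin{itemize}
\item[(a)] for each $p\in\mathcal{S}$, the integer $t$ lies in a fixed residue class of smooth reduction,
\item[(b)] for each odd $p\notin\mathcal{S}$, no $t+c_{ik}$ is divisible by $p^2$,
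\item[(c)] $t$ is large enough for Lemma~\ref{real}.
\end{itemize}
Among the integers $t\leq T$, the number that violate (b) at some prime $p>L$ is $O(T/L+\sqrt{T})$. Our set therefore has density
\[ \prod_{p\in\mathcal{S}}\frac1p\ \prod_{p\notin\mathcal{S},\ p\neq2}\Big(1-\frac{B}{p^2}\Big)>0. \]

Let $t$ lie in this set, and let $p\notin\mathcal{S}$ be odd. At most one $t+c_{ik}$ is divisible by $p$. The corresponding singular point is a node, because $f''(\xi_i)$ and $g''(\zeta_k)$ are $p$-adic units. The model is regular there, because $t+c_{ik}$ has valuation $1$. By Lemma~\ref{model}, the model $\CX_t\otimes\Z_p$ is thus admissible for every prime $p$. The section $\Sigma$ provides a rational point. By Lemma~\ref{real} and Proposition~\ref{criterion}, the surface $X_t$ satisfies Conjecture (E).

Finally, for any given odd $p\notin\mathcal{S}$, the same sieve yields values of $t$ in our set with $p\mid t+c_{11}$. By the Picard--Lefschetz formula, inertia at $p$ then acts non-trivially on $H^2(X_{t,\overline{\Q}},\Q_2)$, through the reflection in the vanishing cycle. Each surface has only finitely many such primes. Hence the $X_t$ fall into infinitely many isomorphism classes. \qed

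\end{document}
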